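\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage,xspace}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Det}{\textsf{$\F$-Detection}\xspace}
\newcommand{\Del}{\textsf{$\F$-Deletion}\xspace}
\newcommand{\Pack}{\textsf{$\F$-Packing}\xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{A Dichotomy for Dynamic Subgraph Detection and Kernelization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\F$ be a finite family of graphs.
We study data structures that report whether a graph contains a member of $\F$ as a subgraph while edges are inserted and deleted.
Constant update time is known for some families, such as a path, and lower bounds are known for some others, such as the triangle.
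In this paper, we determine for every $\F$ whether constant amortized time is possible.

The answer depends on a decidable combinatorial obstruction, which we call a witness.
If $\F$ has no witness, we give a deterministic data structure with $O(1)$ amortized update time.
If $\F$ has a witness, we prove that $\Omega(\log n/\log\log n)$ cell probes per operation are necessary, even with amortization and randomization.
No hardness conjecture is used.
The dichotomy extends to relational structures, and thus to Boolean unions of conjunctive queries with inequalities.

For every family without a witness, the same data structure maintains a polynomial kernel for deleting $k$ vertices to destroy all copies of members of $\F$, and for packing $k$ disjoint copies.
Its amortized update time is $\mathrm{poly}(k)$, independent of the size of the graph.
\end{abstract}

\section{Introduction}
\subsection{Background}
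\subsubsection{Parameterized Algorithms}
A graph is \emph{$\F$-free} if it has no member of $\F$ as a subgraph, not necessarily induced.
\Det asks whether a graph is $\F$-free.
\Del asks for at most $k$ vertices whose removal makes it $\F$-free, and \Pack asks for $k$ vertex-disjoint copies of members of $\F$.
When $\F$ consists of an edge, a star or a path, \Del is \textsf{Vertex Cover}, \textsf{Bounded-Degree Deletion} or \textsf{Path Vertex Cover}, respectively.

For every fixed finite $\F$, both parameterized problems have a \emph{polynomial kernel}, that is, an equivalent instance of size $\mathrm{poly}(k)$ computable in polynomial time.
One lists all the copies and applies the sunflower lemma~\cite{ER60}.

\subsubsection{Dynamic Graphs}
A \emph{dynamic graph} is a data structure that answers queries about a graph undergoing edge insertions and deletions.
Iwata and Oka~\cite{IO14} showed that kernels can be maintained in this setting.
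For \textsf{Vertex Cover} and \textsf{Cluster Vertex Deletion}, their updates take $\mathrm{poly}(k)\log n$ time or less, and a query runs a static algorithm on an instance of size $\mathrm{poly}(k)$.
Alman, Mnich and Vassilevska Williams~\cite{AMV20} treated many more problems.
They asked which problems with linear-time parameterized algorithms admit update and query times that depend on $k$ alone.

\textsf{$d$-Hitting Set} and \textsf{$d$-Set Packing} have dynamic kernels~\cite{AMV20,BHRT21}.
These do not solve \Del or \Pack, since one edge may belong to polynomially many copies.
In fact, even \Det has been understood only in special cases.
Chen et al.~\cite{Chen21} detect a path of fixed length in constant amortized time by maintaining a tree-depth decomposition, building on Dvo\v{r}\'ak, Kupec and T\r{u}ma~\cite{DKT14}.
Dvo\v{r}\'ak and T\r{u}ma~\cite{DT13} handle every pattern in polylogarithmic time, provided that the graph stays in a class of bounded expansion.
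On the negative side, there are conditional lower bounds for triangles~\cite{HKNS15}, directed paths~\cite{AMV20}, $5$-cycles~\cite{Chen21} and the counting of four-vertex patterns~\cite{HHH22}.
Ko~\cite{Ko26a,Ko26b} recently proved unconditional lower bounds for triangles.

The closest classification is due to Berkholz, Keppeler and Schweikardt~\cite{BKS17,BKS18}.
They showed that a Boolean union of conjunctive queries has constant update time if its homomorphic core is q-hierarchical, and that otherwise it needs polynomial time under the online matrix-vector conjecture.
This concerns homomorphisms, which need not be injective.
It does not classify subgraph detection: for example, the core of every undirected bipartite pattern is a single edge.

\subsection{Our Contribution}
We classify all finite families.
The criterion is the existence of a \emph{witness} (Definition~\ref{def:witness}).
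Roughly speaking, a witness cuts a member of $\F$ into two ends and a middle part, in such a way that many middle parts can be assembled into a forest without creating a member of $\F$, as long as the ends are kept apart.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite family of graphs.
\begin{enumerate}
\item If $\F$ has no witness, then \Det has a deterministic dynamic graph with $O(1)$ amortized update time and $O(1)$ query time.
\item If $\F$ has a witness, then every dynamic graph for \Det makes $\Omega(\log n/\log\log n)$ amortized probes per operation in the cell-probe model with cells of polylogarithmic size, even if it is randomized with bounded error.
\end{enumerate}
It is decidable which of the two cases holds.
\end{theorem}

The graphs may be directed or colored, and their edges may have any fixed arity.
Hence the theorem covers every Boolean union of conjunctive queries with inequalities that has no constants and in which every variable occurs in a relational atom.
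Indeed, such a query holds exactly when the database contains a quotient of one of its disjuncts that respects the inequalities.
Table~\ref{tab:results} lists our bounds.

\begin{table}[tb]
\centering
\begin{tabular}{|c|c||c|c|c|}
\hline
Problem & Witness & Update Time & Query Time & Section\\
\hline
\Det & no & $O(1)$ & $O(1)$ & \ref{sec:upper}\\
\Del, \Pack & no & $k^{O(1)}$ & $k^{O(1)}+f(k^{O(1)},k)$ & \ref{sec:upper}\\
\hline
\Det & yes & \multicolumn{2}{c|}{$\Omega(\log n/\log\log n)$ per operation} & \ref{sec:lower}\\
\hline
\end{tabular}
\caption{Our results. Update times are amortized, and $f(|G|,k)$ is the running time of any static algorithm for the problem. Hidden constants depend on $\F$.}
\label{tab:results}
\end{table}

\subsubsection{Dynamic Graph for Families without a Witness}
In Section~\ref{sec:upper}, we give one algorithm that works for all families without a witness.
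It needs no promise about the graph or about the size of an optimal solution.
It also maintains kernels for \Del and \Pack with $\mathrm{poly}(k)$ update time.
Since \Det is \Del with $k=0$ and \Pack with $k=1$, no other family admits time bounds that depend on $k$ alone.
This answers the question of~\cite{AMV20} for all of these problems.

The algorithm stores small tuples of vertices, called records, and packs similar records into sunflowers.
The records left over always have a small hitting set.
Whenever a record changes, a bounded search starts from it and follows these hitting sets.
The search need not reach a whole copy of a pattern.
However, among the records inside a given copy, the one that changed last can search until each of the others lies in a sunflower whose core has been reached.
The main step of the proof shows that, if there is no witness, such sunflowers already force some member of $\F$ to be present.

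\subsubsection{Lower Bound for Families with a Witness}
In Section~\ref{sec:lower}, we lay out a witness along a Ramanujan graph of large girth.
The data structure must then distinguish a node adjacent to a marked node from a node far from all marks.
We bound the cost of this task by cell sampling, a technique of Panigrahy, Talwar and Wieder~\cite{PTW10} and Larsen~\cite{Larsen12}.
Ramanujan graphs of large girth were used in cell-probe lower bounds by Sommer, Verbin and Yu~\cite{SVY09}, and marking rows and columns of a matrix is the usual form of the reductions in~\cite{HKNS15,BKS17}.

\subsubsection{Witnesses for Undirected Graphs}
In Section~\ref{sec:examples}, we apply the criterion to ordinary graphs.
Every family that contains a path or a subdivided star has constant update time, and no family without a forest does.
Trees occur on both sides.
If two leaves are added at each end of a path of length $d$, the resulting tree can be detected in constant time exactly when $d\le4$.

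Our constants are very large, so for particular families the specialized algorithms of~\cite{AMV20,BKS17,Chen21} are faster.
Induced patterns, as in \textsf{Cluster Vertex Deletion}, are not covered.
We leave open whether the upper bound can be made worst-case, and whether every family with a witness requires polynomial time.

\section{Notations}\label{sec:notation}
We fix finitely many edge labels.
Each has a positive arity and is either ordered or unordered.
An \emph{edge} is a label with a tuple of vertices, taken up to reordering if the label is unordered, and a \emph{graph} is a vertex set with a set of edges.
A graph \emph{contains} $H$ if some injective map from $V(H)$ to its vertices sends edges to edges with the same label.
Graphs used only in proofs may be countably infinite.
We write $A\oplus_C A'$ for the union of $A$ and a copy of $A'$ that shares exactly the vertex set $C$ with $A$.
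Let $[a]=\{1,\dots,a\}$.

Throughout, $\F$ is a fixed nonempty finite family of finite graphs, each with at least one edge and no isolated vertex.
Its members have at most $h$ vertices and at most $g$ edges.
The dynamic input $G$ has $n$ vertices and initially no edges.
As in~\cite{BKS18,Chen21}, an access to a table indexed by $O(1)$ vertices takes constant time.
This holds deterministically with direct addressing in $n^{O(1)}$ lazily initialized cells, and in expectation with hashing.

A \emph{split} of a graph $H$ consists of sets $R,C\subseteq V(H)$ and three edge sets whose union is $E(H)$.
The \emph{row edges} have all their vertices in $R$, the \emph{column edges} have all their vertices in $C$, and the \emph{links} are unrestricted.

Let $M$ be an ordinary bipartite graph.
We call its vertices \emph{nodes}, the nodes on its two sides \emph{rows} and \emph{columns}, and its edges \emph{entries}.
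Let $\mu$ be a set of \emph{marked} nodes.
Given a split of $H$, we define a graph $H[M,\mu]$.
Its vertices are
\begin{itemize}
\item one copy of $R\cap C$,
\item one copy of $R\setminus C$ for each row, and one copy of $C\setminus R$ for each column, and
\item one copy of $V(H)\setminus(R\cup C)$ for each entry.
\end{itemize}
In this way each row has a copy of $R$, each column has a copy of $C$, and each entry together with its two ends has a copy of $V(H)$.
We put the links on every entry, the row edges on every marked row, and the column edges on every marked column.
If a marked row is adjacent to a marked column, then $H[M,\mu]$ contains $H$.

\begin{definition}[Witness]\label{def:witness}
A marking is \emph{sparse} if at most one column is marked and no connected component has two marked nodes.
A split of a member $H\in\F$ is a \emph{witness} if $H[T,\mu]$ is $\F$-free for every finite bipartite forest $T$ and every sparse marking $\mu$ of $T$.
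\end{definition}

For example, take the triangle $txy$ with $R=\{t,x\}$, $C=\{t,y\}$, row edge $tx$, column edge $ty$ and link $xy$.
Then $H[T,\mu]$ is $T$ with one more vertex adjacent to the marked nodes.
For sparse $\mu$ this is a forest, so the triangle has a witness.

A copy of a member of $\F$ has at most $g$ edges, and each edge of $H[T,\mu]$ comes from an entry or a mark.
Thus it is enough to test forests with at most $g$ entries, at most $g$ marks and no unmarked isolated node.
There are finitely many such tests, which proves the decidability in Theorem~\ref{thm:main}.

\section{Dynamic Graph for Families without a Witness}\label{sec:upper}
\subsection{Problem Definition and Time Complexity}
The following theorem contains the first part of Theorem~\ref{thm:main} as the case $k=1$.

\begin{theorem}\label{thm:upper}
Suppose that $\F$ has no witness, and let $k\ge1$.
Then $G$ can be stored in a deterministic data structure with these operations.
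\begin{enumerate}
\item Insert or delete an edge, in $k^{O(1)}$ amortized time.
\item Decide whether $G$ is $\F$-free, in $O(1)$ time.
\item Output, in $k^{O(1)}$ time, a subgraph $G'$ of $G$ and a family of $O(k^h)$ vertex sets of size at most $h$, such that for every set $Z$ of at most $k$ vertices the following are equivalent: $G-Z$ is $\F$-free; $G'-Z$ is $\F$-free; $Z$ meets every set of the family.
\end{enumerate}
\end{theorem}

The graph $G'$ is a kernel for \Del.
If the theorem is used with $hk$ in place of $k$, it is also a kernel for \Pack.
To see this, take $k$ disjoint copies in $G$.
If one of them is not in $G'$, let $Z$ be the vertex set of the others and replace that copy by one in $G'-Z$.
Repeating this moves all the copies into $G'$.

We use the parameters
\[
\lambda_0=0,\qquad \lambda_u=g(\lambda_{u-1}+1)+1,\qquad L=\lambda_{2^h}+1,\qquad D=k+h(gL+1)+1 .
\]
Here $L$ is the index of the top layer and depends only on $\F$, and $D$ is the size of a sunflower.

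\subsection{Data Structure}
The stored objects are listed in Table~\ref{tab:vars}.

\begin{table}[tb]
\centering
\begin{tabular}{|c|l|}
\hline
record $(\sigma,b)$ & a shape $\sigma$ and a tuple $b$ of distinct vertices\\
\hline
bucket $(\sigma,J,c)$ & the records $(\sigma,b)$ with $b|_J=c$\\
\hline
group & a sunflower of records in one bucket\\
\hline
pool & the records of a bucket that are in none of its groups\\
\hline
$Y(\sigma,J,c)$ & at most $hD$ vertices, including a free vertex of every record in the pool\\
\hline
\end{tabular}
\caption{Objects stored by the algorithm.}
\label{tab:vars}
\end{table}

\subsubsection{Shapes and Records}
A \emph{shape} $\sigma$ has a layer in $\{0,\dots,L\}$, an arity $a(\sigma)\in[h]$, and a \emph{pattern} $\Gamma_\sigma$.
The pattern is a countable graph whose vertex set includes the \emph{roots} $1,\dots,a(\sigma)$.

A shape of layer $0$ and arity $a$ is a single edge with vertex set $[a]$, and this edge is its pattern.
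For $\ell\ge1$, an \emph{attachment} for layer $\ell$ and arity $a$ is a triple $(\tau,J,\iota)$, where $\tau$ is a shape of layer less than $\ell$, $J\subseteq[a(\tau)]$, and $\iota\colon J\to[a]$ is injective.
Every set $\Theta$ of such attachments defines a shape $(\ell,a,\Theta)$.
To build its pattern, start with the roots $[a]$.
For each $(\tau,J,\iota)\in\Theta$, add countably many disjoint copies of $\Gamma_\tau$, and identify each root $j\in J$ of each copy with $\iota(j)$.

The number of shapes is a constant.
Whether $\Gamma_\sigma$ is $\F$-free can be precomputed, since $g$ copies for each attachment suffice for this test.

A \emph{record} is a pair $Q=(\sigma,b)$, where $b$ is a tuple of $a(\sigma)$ distinct vertices of $G$.
We write $B(Q)$ for the set of these vertices, and $\Gamma(Q)$ for $\Gamma_\sigma$ with each root $i$ renamed to $b_i$.
In layer $0$ we store, for each edge of $G$ with at most $h$ vertices, one record whose pattern is that edge.
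The records in the other layers are created by the update algorithm.
A stored record of layer $L$ is an \emph{alarm} if its pattern is not $\F$-free.

\subsubsection{Buckets}
For a shape $\sigma$ of layer less than $L$, a set $J\subseteq[a(\sigma)]$ and a map $c\colon J\to V(G)$, the \emph{bucket} $(\sigma,J,c)$ consists of the stored records $(\sigma,b)$ with $b|_J=c$.
The vertices $b_i$ with $i\notin J$ are the \emph{free} vertices of the record in this bucket.
Each bucket is partitioned into \emph{groups} and a \emph{pool}.
A group consists of $D$ records whose sets of free vertices are pairwise disjoint.
As an exception, when $J=[a(\sigma)]$ the bucket has at most one record, and this record is a group by itself.
A bucket is \emph{active} if it has a group.

A record $((\ell,a,\Theta),b)$ \emph{relies on} the buckets $(\tau,J,b\circ\iota)$ for $(\tau,J,\iota)\in\Theta$.
After every update, each stored record will rely only on active buckets.

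To find groups we use a dynamic kernel for hitting sets.
Such kernels are due to Alman et al.~\cite{AMV20} and Bannach et al.~\cite{BHRT21}; we include a short proof of the version we need.

\begin{lemma}\label{lem:rep}
Let $s\in[h]$ and $K\ge1$.
For a changing set $\A$ of $s$-tuples, we can maintain in $O(1)$ time per change a subset $\A'$ of size $O(K^s)$ such that any set of at most $K$ vertices that meets all tuples of $\A'$ meets all tuples of $\A$.
\end{lemma}
\begin{proof}
Let $c_s=1$ and $c_j=Ksc_{j+1}+1$.
We filter $\A$ in stages, one for each $J\subsetneq[s]$, in order of nonincreasing $|J|$.
The stage for $J$ divides its input into classes of tuples that agree on $J$.
It keeps any $c_{|J|}$ tuples of each class, or the whole class if it is smaller.
With lists of kept and dropped tuples for each class, one change to the input of a stage causes at most two changes to its output.
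The last stage outputs at most $c_0=O(K^s)$ tuples.

Suppose that a set $Z$ with $|Z|\le K$ misses a tuple $b$ dropped at stage $J$.
For each $i\notin J$ and $z\in Z$, at most $c_{|J|+1}$ of the kept tuples of its class have $z$ in position $i$.
This follows from the earlier stage for $J\cup\{i\}$, or from distinctness if $J\cup\{i\}=[s]$.
Hence $Z$ also misses one of the $c_{|J|}$ kept tuples.
By induction it misses a tuple of $\A'$.
\end{proof}

We apply Lemma~\ref{lem:rep} with $K=hD$ to the free vertices of the records in each pool.
A bucket that has changed is \emph{repaired} as follows.
New records enter the pool.
Deleted records are removed, and if one of them was in a group, the surviving members of that group return to the pool.
Then we greedily compute a maximal disjoint subfamily of $\A'$.
If it has at least $D$ members, we move $D$ of them into a new group and repeat.
Otherwise, we let $Y(\sigma,J,c)$ be its union.
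This set has at most $hD$ vertices and meets every tuple of $\A'$.
Therefore it contains a free vertex of every record in the pool.

\subsection{Algorithm}
\subsubsection{Update}
A record is \emph{touched} when it is created, and whenever it moves between the pool and a group in one of its buckets.
Algorithm~\ref{alg:update} processes the layers from the bottom up and starts a search from every touched record.

\begin{algorithm}[tb]
\caption{insert or delete an edge $e$}
\label{alg:update}
\begin{algorithmic}[1]
\State create or delete the record of $e$ in layer $0$
\For{$\ell=1,\dots,L$}
  \State repair the changed buckets of layer $\ell-1$
  \State delete every record of layer $\ell$ that relies on an inactive bucket \label{line:delete}
  \ForAll{stored records $Q$ of layer less than $\ell$ touched during this update}
    \State \Call{Search}{$B(Q),\ell$}
  \EndFor
\EndFor
\Statex
\Procedure{Search}{$R,\ell$}
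  \State $b:=$ the vertices of $R$ in increasing order
  \ForAll{shapes $\sigma$ of layer $\ell$ and arity $|R|$}
    \If{$(\sigma,b)$ relies only on active buckets and is not stored}
      \State create $(\sigma,b)$
    \EndIf
  \EndFor
  \If{$|R|<h$}
    \ForAll{shapes $\tau$ of layer less than $\ell$, sets $J\subsetneq[a(\tau)]$ and injective $c\colon J\to R$}
      \ForAll{$y\in Y(\tau,J,c)\setminus R$}
        \State \Call{Search}{$R\cup\{y\},\ell$}
      \EndFor
    \EndFor
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

Note that when a bucket becomes active, we do not look for all the records that could rely on it.
There may be too many of them, and we will see that they are not needed.

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:update} takes $k^{O(1)}$ amortized time.
\end{lemma}
\begin{proof}
Let $n_\ell$ be the number of creations in layer $\ell$ over a sequence of updates.
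It also bounds the number of deletions in that layer, and $n_0$ is at most the number of updates.
A record lies in at most $2^h$ buckets, and its deletion breaks at most one group in each.
So records of layer $\ell$ enter pools $O(Dn_\ell)$ times and are touched $O(Dn_\ell)$ times.
Each change of a pool costs $D^{O(1)}$ time for repairs, and each touch starts at most $L$ searches.

A search has fewer than $h$ levels of recursion and $O(D)$ branches per call, and each call creates $O(1)$ records.
Thus $n_\ell=O(D^h)(n_0+\dots+n_{\ell-1})$.
Every bucket keeps a list of the records relying on it, so line~\ref{line:delete} takes $O(1)$ time per deleted record.
Since $L$ is a constant and $D=O(k)$, the total time is $n_0k^{O(1)}$ plus $O(1)$ per update.
\end{proof}

\subsubsection{Query}
We count the alarms, and we report that $G$ is $\F$-free if there are none.
We also apply Lemma~\ref{lem:rep} with $K=k$ to the alarms of each shape.
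Let $\A^*$ be the set of the $O(k^h)$ alarms that are kept.

For the third operation, select one group in each active bucket that is visited below.
For a record $P$ of layer $0$, let $G_P$ be its edge.
For any other record $P$, let $G_P$ be the union of the graphs $G_Q$ over all members $Q$ of the selected groups of the buckets on which $P$ relies.
Then $G_P$ is a subgraph of $G$, and it can be computed in $O(D^L)$ time.
We output $G'=\bigcup_{P\in\A^*}G_P$ and the family $\{B(P)\mid P\in\A^*\}$.

\begin{lemma}\label{lem:sound}
If $P$ is an alarm and $Z$ is a set of at most $k$ vertices disjoint from $B(P)$, then $G_P-Z$ contains a member of $\F$.
\end{lemma}
\begin{proof}
Unwinding the definition of $\Gamma(P)$ gives a rooted tree of depth at most $L$.
Its nodes are copies of patterns, and the children of a copy are the copies attached to it.
Every edge of $\Gamma(P)$ comes from a node of layer $0$.
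Hence a member of $\F$ in $\Gamma(P)$ is covered by a rooted subtree with at most $gL+1$ nodes.

From the top down, we assign to each node of this subtree a record of the same shape, and we map the roots of its pattern to the vertices of that record.
The top node receives $P$.
For a child attached by $(\tau,J,\iota)$, the roots in $J$ are already mapped.
Their images determine a bucket on which the parent's record relies, so this bucket is active.
The vertices used so far together with $Z$ number at most $k+h(gL+1)<D$.
The selected group therefore has a member whose free vertices avoid them, and we assign this member to the child.
The resulting map is injective, avoids $Z$, and sends the edges at the leaves to edges of $G_P$.
\end{proof}

\begin{lemma}\label{lem:complete}
Suppose that $\F$ has no witness.
If $G$ has a copy of a member of $\F$ with vertex set $S$, then there is an alarm $P$ with $B(P)\subseteq S$.
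\end{lemma}

We prove this through Lemmas~\ref{lem:search} and~\ref{lem:extend}.
Fix a moment between two updates; all records below are stored at this moment.
A record $Q=(\sigma,b)$ is \emph{grouped over} a vertex set $R$ if it lies in a group of the bucket $(\sigma,J,b|_J)$, where $J=\{i\mid b_i\in R\}$.
This always holds when $B(Q)\subseteq R$.

For a set $\Q$ of records, the \emph{flower} $\Phi(\Q,R)$ is the following graph.
Start with the vertex set $R$.
For each $Q\in\Q$, add countably many copies of $\Gamma(Q)$, in which the roots in $B(Q)\cap R$ are kept and all other vertices are new.
Whether or not $\Q$ and $\Q'$ are disjoint, there is an isomorphism fixing $R$,
\begin{equation}\label{eq:absorb}
\Phi(\Q\cup\Q',R)\cong\Phi(\Q,R)\oplus_R\Phi(\Q',R).
\end{equation}

\begin{lemma}\label{lem:search}
Let $S$ be a set of at most $h$ vertices.
\begin{enumerate}
\item[(a)] Let $\ell\le L$, and let $\Q$ be a nonempty set of records of layers less than $\ell$ whose vertices lie in $S$.
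There is a set $R\subseteq S$ that includes $B(Q_0)$ for some $Q_0\in\Q$ and over which all records of $\Q$ are grouped.
Moreover, there is a record $P$ of layer $\ell$ with $B(P)=R$ and $\Gamma(P)\cong\Phi(\Q,R)$, by an isomorphism fixing $R$.
\item[(b)] If a record $Q$ of layer $j<L$ is grouped over $R$, then there is a record $Q'$ of layer $j+1$ with $B(Q')=B(Q)$ and $\Gamma(Q')\cong B(Q)\oplus_{R\cap B(Q)}\Phi(\{Q\},R\cap B(Q))$, by an isomorphism fixing $B(Q)$.
Here $B(Q)$ is viewed as an edgeless graph.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the last update in which a member of $\Q$ was touched, and let $Q_0$ be such a member.
Since the repairs of that update, every member of $\Q$ has been stored and has remained in the same groups and pools.
We follow one branch of the call \textsc{Search}$(B(Q_0),\ell)$ in that update, starting with $R=B(Q_0)$.

Suppose that some $Q\in\Q$ is not grouped over $R$.
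Then it is in the pool of the corresponding bucket.
The set $Y$ of this bucket contained a free vertex of $Q$, that is, a vertex $y\in B(Q)\setminus R\subseteq S\setminus R$.
In particular $|R|<h$, and the search made a call with $R\cup\{y\}$.
We follow this call.
Eventually we reach a set $R$ over which all members of $\Q$ are grouped.

The call with this $R$ ensured that the record $P$ of layer $\ell$ on $R$ that relies on exactly these buckets was stored.
Its pattern is $\Phi(\Q,R)$.
The groups containing the members of $\Q$ have not been broken since then, so $P$ has not been deleted.

(b) In the last update that touched $Q$, the call \textsc{Search}$(B(Q),j+1)$ ensured that the record on $B(Q)$ that relies only on the bucket of $Q$ over $R$ was stored.
It has survived for the same reason.
\end{proof}

The next lemma is the only place where we use the absence of a witness.
It shows that a flower on a part of $S$ can be extended to a flower on all of $S$ without creating a member of $\F$.
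For a family $\U$ of subsets of $S$, let $\U_j$ be the set of records $Q$ of layer at most $j$ with $B(Q)\in\U$.
We call $\U$ \emph{upward closed} if it is closed under taking supersets within $S$.

\begin{lemma}\label{lem:extend}
Suppose that $\F$ has no witness, and let $|S|\le h$.
Let $\U$ be upward closed with $|\U|\le u$, and let $j\ge0$ satisfy $j+\lambda_u<L$.
Suppose that all records of $\U_{j+\lambda_u}$ are grouped over $C\subseteq S$.
Then for every graph $N$ with $C\subseteq V(N)$,
\[
N\oplus_C\Phi(\U_{j+\lambda_u},C)\text{ is $\F$-free}
\quad\Longrightarrow\quad
N\oplus_C\Phi(\U_j,S)\text{ is $\F$-free}.
\]
\end{lemma}
\begin{proof}
We use induction on $u$.
If $\U_j$ is empty, then $\Phi(\U_j,S)$ has no edges and the claim holds.
This covers $u=0$.

Otherwise, let $m=j+\lambda_u-1$ and apply Lemma~\ref{lem:search}(a) to $\U_m$ with $\ell=m+1$.
We obtain a set $R$, which belongs to $\U$ by upward closure, and a record $P\in\U_{m+1}$ with $B(P)=R$ and $\Gamma(P)\cong\Phi(\U_m,R)$.
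Let $\E$ consist of the members of $\U$ that are not subsets of $R$.
Then $\E$ is upward closed and $|\E|\le u-1$.
All records of $\E_m$ are grouped over both $R$ and $C$.

Put
\[
K=\Phi(\U_j\setminus\E_j,R),\qquad E=\Phi(\E_j,S),\qquad \widehat H=N\oplus_C\Phi(\U_j,S).
\]
The records in $\U_j\setminus\E_j$ have all their vertices in $R$.
Therefore $\widehat H=K\cup N\cup E$, where
\[
V(K)\cap V(E)=R,\qquad V(N)\cap V(E)=C,\qquad V(K)\cap V(N)=R\cap C .
\]
We split $\widehat H$ with vertex sets $V(K)$ and $V(N)$, taking the edges of $K$, $N$ and $E$ as row edges, column edges and links.
We will show that $\widehat H[T,\mu]$ is $\F$-free whenever $T$ is a finite forest with at most $g$ entries and $\mu$ is sparse.
This suffices.
Indeed, if $\widehat H$ contained some $H\in\F$, the restriction of the split to $H$ would then be a witness.

Adding nodes and marks only enlarges $\widehat H[T,\mu]$, and unmarked isolated nodes contribute no edges.
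So we may assume that exactly one column is marked and that every component of $T$ has exactly one mark.
Call the marked nodes \emph{reached}.
Order the entries so that each joins a node already reached to a new node, which then becomes reached.
Let
\[
m_i=m-i(\lambda_{u-1}+1),\qquad\text{so that } m_i\ge m_g=j \text{ for } 0\le i\le g .
\]
Let $X_i$ be the part of $\widehat H[T,\mu]$ given by the marks and the first $i$ entries, with the following additions.
On the copy of $R$ at each reached row we glue $\Phi(\E_{m_i},R)$.
On the copy of $C$ at each reached column we glue $\Phi(\E_{m_i},C)$.
We prove by induction on $i$ that $X_i$ is $\F$-free.

In $X_0$, the marked column carries $N\oplus_C\Phi(\E_m,C)$.
Each marked row carries $K\oplus_R\Phi(\E_m,R)$, which embeds into $\Phi(\U_m,R)\cong\Gamma(P)$ with $R$ fixed.
Different marked nodes share only $R\cap C$.
On the other hand, $\Phi(\{P\},C)$ consists of countably many copies of $\Gamma(P)$ that share exactly $R\cap C$.
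Thus $X_0$ embeds into
\[
N\oplus_C\Phi(\E_m,C)\oplus_C\Phi(\{P\},C)\ \subseteq\ N\oplus_C\Phi(\U_{m+1},C),
\]
which is $\F$-free by assumption.

Now suppose that $X_i$ is $\F$-free and that entry $i+1$ leads from a reached row to a new column.
The other case is the same with $R$ and $C$ exchanged.
Identify $R$ with its copy at this row.
By~\eqref{eq:absorb}, $X_i\oplus_R\Phi(\E_{m_i},R)$ is isomorphic to $X_i$ and is therefore $\F$-free.
We apply the induction hypothesis for $u-1$ to the family $\E$, the set $R$ and the graph $X_i$.
Since $m_i-\lambda_{u-1}=m_{i+1}+1$, it shows that
\begin{equation}\label{eq:step}
X_i\oplus_R\Phi(\E_{m_{i+1}+1},S)\quad\text{is $\F$-free.}
\end{equation}

The vertices of $S\setminus R$ are new in this graph.
We use $C\setminus R$ for the new column and $S\setminus(R\cup C)$ for the new entry.
The added flower contains $E$, which supplies the links of that entry.
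Every $Q\in\E_{m_{i+1}}$ is grouped over $C$, so Lemma~\ref{lem:search}(b) gives a record $Q'\in\E_{m_{i+1}+1}$ whose pattern contains the flower of $Q$ on $C\cap B(Q)$.
By~\eqref{eq:absorb}, the added flower therefore contains $E\oplus_C\Phi(\E_{m_{i+1}},C)$ with $S$ fixed.
At the previously reached nodes, the flowers required in $X_{i+1}$ are subgraphs of those in $X_i$.
Hence $X_{i+1}$ embeds into the graph~\eqref{eq:step}.

The last $X_i$ contains all edges of $\widehat H[T,\mu]$, which is thus $\F$-free.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Let $\U$ be the family of all subsets of $S$.
Apply Lemma~\ref{lem:search}(a) to $\U_{L-1}$ with $\ell=L$.
We obtain a set $C\subseteq S$ over which all records of $\U_{L-1}$ are grouped, and a record $P$ of layer $L$ with $B(P)=C$ and $\Gamma(P)\cong\Phi(\U_{L-1},C)$.

Suppose that $P$ is not an alarm.
Use Lemma~\ref{lem:extend} with $u=2^h$, $j=0$ and the edgeless graph on $C$ as $N$.
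Since $\lambda_{2^h}=L-1$, it shows that $\Phi(\U_0,S)$ is $\F$-free.
But this graph has every edge of $G$ inside $S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Lemma~\ref{lem:time} gives the update time.
Lemma~\ref{lem:sound} with $Z=\emptyset$ and Lemma~\ref{lem:complete} show that the second operation is correct.

For the third operation, let $|Z|\le k$.
If $G-Z$ is $\F$-free, then so is $G'-Z$.
If $G'-Z$ is $\F$-free, then $Z$ meets $B(P)$ for all $P\in\A^*$ by Lemma~\ref{lem:sound}.
If $Z$ meets these sets, then it meets the vertex sets of all alarms by Lemma~\ref{lem:rep}, and $G-Z$ is $\F$-free by Lemma~\ref{lem:complete}.
\end{proof}

\section{Lower Bound for Families with a Witness}\label{sec:lower}
\subsection{Problem Definition and Time Complexity}
In the cell-probe model, memory consists of $w$-bit cells with $w$-bit addresses, and the cost of an operation is the number of cells it accesses.
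The initial memory is arbitrary, and the data structure may read a random string for free.
The following is the second part of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:lower}
Suppose that $\F$ has a witness, and let $\log n\le w\le\log^{O(1)}n$.
Consider a data structure for \Det that, on every fixed sequence of $s$ operations, makes at most $ts$ probes in expectation and answers each query correctly with probability at least $2/3$.
Then $t=\Omega(\log n/\log\log n)$.
\end{theorem}

By taking the majority of a constant number of independent instances, we assume that the error probability is at most $1/1000$.
By storing a counter for each edge, we assume that the data structure accepts multisets of edges.
These changes replace $t$ by $O(t+1)$ and $w$ by $O(w)$.
Throughout the section, $n$ is sufficiently large.

\subsection{Hard Instance}
We use the graphs of Lubotzky, Phillips and Sarnak~\cite{LPS88}.
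For primes $p,q\equiv1\pmod4$ with $q>p^8$, they construct a connected $(p+1)$-regular graph of girth at least $2\log_pq$ whose eigenvalues other than $\pm(p+1)$ have absolute value at most $2\sqrt p$.
It is either bipartite with $q(q^2-1)$ vertices or nonbipartite with half as many.
In the second case we take its bipartite double cover.

Choose $q$ within a factor of two below $n^{1/4}$, and $p$ within a factor of two below $q^{1/(10g)}$.
Such primes exist by the prime number theorem for arithmetic progressions.
We obtain a bipartite graph $M$ with $\nu=q(q^2-1)/2$ rows and as many columns.
It has girth greater than $g$ and degree $\Delta=p+1=n^{\Omega(1)}$, and $\Delta^g=O(q^{1/10})$.

Let $Y$ be a set of $\beta\nu$ columns, and let $d_Y(x)$ be the number of neighbors of a row $x$ in $Y$.
The eigenvalue bound gives $\sum_x(d_Y(x)-\beta\Delta)^2\le4\Delta\beta\nu$.
Consequently,
\begin{equation}\label{eq:expand}
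\text{the fraction of rows $x$ with } d_Y(x)\le\beta\Delta/2 \text{ is at most } \frac{16}{\beta\Delta}.
\end{equation}

Fix a witness $H$.
The graph $H[M,\mu]$ has $O(\nu\Delta)\le n$ vertices, and a node can be marked or unmarked with at most $g$ updates.

\begin{lemma}\label{lem:gap}
Suppose that $\mu$ marks exactly one column.
If this column is adjacent to a marked row, then $H[M,\mu]$ is not $\F$-free.
If all marked nodes are at pairwise distance greater than $g$, then $H[M,\mu]$ is $\F$-free.
\end{lemma}
\begin{proof}
In the first case the graph contains $H$.
In the second case, a copy of a member of $\F$ would use at most $g$ entries of $M$.
These entries form a forest, and none of its components contains two marks.
This contradicts the definition of a witness.
\end{proof}

Let $c=5g+1$, $\theta=\lceil100ct\rceil$ and $m=30w\theta$.
We may assume $\theta\le\log n$, so $m$ is polylogarithmic and at most $2^w$.
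A \emph{test} of a column marks it, asks a query, and unmarks it.
The hard sequence first builds $H[M,\emptyset]$ and then performs $\nu\Delta$ independent rounds.
Each round does the following.
\begin{enumerate}
\item Mark $m$ independent uniformly random rows $X=(x_1,\dots,x_m)$.
\item Test $m$ independent uniformly random columns, one after another.
\item Unmark the rows.
\end{enumerate}
There are at most $c\nu\Delta m$ operations.
Hence some round has expected cost at most $ctm$, and some test in that round has expected cost at most $ct$.
We fix this round and this test.

Let $\xi$ consist of the random string and all random choices made before the fixed test, except $X$.
Let $W$ be the set of cells written from the beginning of the round up to that test.
Let $Y$ be the set of columns $y$ for which the test, if run on $y$, makes at most $\theta$ probes and answers ``$\F$-free''.
Both $W$ and $Y$ are determined by $\xi$ and $X$.
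For a set $Y'$ of columns, put $d(X,Y')=\sum_{i=1}^md_{Y'}(x_i)$.

\begin{lemma}\label{lem:good}
For some value of $\xi$, at least half of the tuples $X$ satisfy
\[
|W|\le m\theta,\qquad |Y|\ge\nu/2,\qquad d(X,Y)\le m\Delta/100 .
\]
\end{lemma}
\begin{proof}
We have $\mathbb{E}|W|\le m\theta/100$.
Some two of the $m$ rows and the tested column are within distance $g$ with probability $O(m^2\Delta^g/\nu)=o(1)$.
By Lemma~\ref{lem:gap} and Markov's inequality, a random column is outside $Y$ with probability at most $o(1)+1/1000+1/100\le1/50$.
A neighbor of $x_i$ belongs to $Y$ only if the answer is wrong, so $\mathbb{E}\,d(X,Y)\le m\Delta/1000$.

By Markov's inequality, the three conditions fail with probabilities at most $1/100$, $1/25$ and $1/10$.
Averaging over $\xi$ completes the proof.
\end{proof}

\subsection{Cell Sampling}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $\xi$ as in Lemma~\ref{lem:good}, and call the tuples $X$ described there \emph{good}.
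The memory at the beginning of the round is now fixed.
We stop the test if it tries to make more than $\theta$ probes.
Otherwise we append probes to the first unprobed addresses, so that it visits exactly $\theta$ distinct cells.

Let $\Sigma$ contain each address independently with probability $1/m$, and put $\rho=m^{-\theta}$.
Let $Y_\Sigma$ consist of the columns in $Y$ whose tests visit only cells in $\Sigma$.
For a good $X$, consider
\[
\Psi=|Y_\Sigma|\left(1-\frac{|W\cap\Sigma|}{8\theta}\right)-\frac{4\nu}{m\Delta}\,d(X,Y_\Sigma).
\]
Each $y\in Y$ belongs to $Y_\Sigma$ with probability $\rho$.
Conditioned on this event, the expectation of $|W\cap\Sigma|$ is at most $\theta+|W|/m\le2\theta$.
Therefore
\[
\mathbb{E}\,\Psi\ge\rho\left(\frac34\cdot\frac\nu2-\frac{4\nu}{100}\right)\ge\frac{\rho\nu}{3}.
\]
Since $\Psi\le\nu$, we have $\Psi\ge\rho\nu/6$ with probability at least $\rho/6$.
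So we can fix one $\Sigma$ for which this inequality holds for at least a $\rho/12$ fraction of all tuples $X$.
For each of these tuples,
\begin{equation}\label{eq:sample}
|W\cap\Sigma|<8\theta,\qquad |Y_\Sigma|\ge\frac{\rho\nu}{6},\qquad d(X,Y_\Sigma)\le\frac{m\Delta}{4}\cdot\frac{|Y_\Sigma|}{\nu}.
\end{equation}

We now bound this fraction from above, assuming that $\rho\Delta\ge6144$.
The addresses and contents of the cells in $W\cap\Sigma$ determine the contents of all cells in $\Sigma$ just before the test.
Hence they determine $Y_\Sigma$.
It follows that at most $(2^{2w}+1)^{8\theta}\le2^{24w\theta}$ different sets $Y_\Sigma$ occur in~\eqref{eq:sample}.

Fix one such set $Y'$, of size $\beta\nu$ with $\beta\ge\rho/6$.
By~\eqref{eq:expand}, at most a $1/64$ fraction of the rows have $d_{Y'}(x)\le\beta\Delta/2$.
The last inequality in~\eqref{eq:sample} requires at least half of $x_1,\dots,x_m$ to be such rows.
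This holds for at most a $2^m64^{-m/2}=4^{-m}$ fraction of the tuples.
Summing over $Y'$ gives
\[
2^{-w\theta-4}\le\frac{\rho}{12}\le2^{24w\theta}\,4^{-m}=2^{-36w\theta},
\]
which is impossible.

Thus $m^\theta>\Delta/6144$.
Since $\Delta=n^{\Omega(1)}$ and $m$ is polylogarithmic, $\theta=\Omega(\log n/\log\log n)$, and the same bound holds for $t$.
\end{proof}

\section{Witnesses for Undirected Graphs}\label{sec:examples}
In this section all graphs are simple and undirected.
A \emph{spider forest} is a forest in which each component has at most one vertex of degree at least three.
For $d\ge1$, let $I_d$ be the tree obtained from a path $p_0\cdots p_d$ by adding two leaves at each end.

\begin{theorem}\label{thm:examples}
\begin{enumerate}
\item If some member of $\F$ is a spider forest, then $\F$ has no witness.
\item If no member of $\F$ is a forest, then $\F$ has a witness.
\item The family $\{I_d\}$ has a witness if and only if $d\ge5$.
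\end{enumerate}
\end{theorem}

A \emph{crossing path} of a split is a path from $R\setminus C$ to $C\setminus R$ whose inner vertices are outside $R\cup C$.
Let $T^r$ be the graph obtained from $T$ by replacing each entry with a path of length $r$.

\begin{lemma}\label{lem:cross}
If a split of $H$ has a crossing path of length $r$, then $H[T,\emptyset]$ contains $T^r$.
If it has no crossing path, then $H$ embeds into $H[T_0,\mu_0]$, where $T_0$ consists of two disjoint entries and $\mu_0$ marks the row of the first and the column of the second.
This embedding maps $R$ and $C$ to their copies at the marked nodes.
\end{lemma}
\begin{proof}
All edges of a crossing path are links, which gives the first claim.
Without a crossing path, no edge joins $R\setminus C$ to $C\setminus R$, and no component of $H-(R\cup C)$ has neighbors in both sets.
Map the components with a neighbor in $R\setminus C$ to the first entry, and the others to the second.
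\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
(1) For every $r$, a given spider forest is contained in $T^r$ for a suitable tree $T$.
So by Lemma~\ref{lem:cross}, no split is a witness, whether or not it has a crossing path.

(2) The \emph{$2$-core} of a graph is its largest subgraph of minimum degree at least two.
Every member of $\F$ has a nonempty $2$-core.
Call one of these cores \emph{minimal} if it has no other one as a proper subgraph, up to isomorphism.
Among the minimal cores, choose $K$ with the smallest minimum degree $\delta$, and let it be the core of $H\in\F$.
Let $x$ have degree $\delta$ in $K$, let $y$ be a neighbor of $x$ in $K$, and let $X$ consist of $x$ and the trees of $H$ hanging from $x$ outside $K$.

Take $R=X\cup(N_K(x)\setminus\{y\})$ and $C=V(H)\setminus X$.
The only link is $xy$, the other edges meeting $X$ are row edges, and the rest are column edges.
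Consider a sparse marking of a forest $T$.
Each component has at most one mark, so repeatedly deleting unmarked leaves removes all the links from $H[T,\mu]$.
The copies of the hanging trees can be removed in the same way.
What remains is a subgraph of $H-X$, together with copies of $x$ of degree at most $\delta-1$.

If $H[T,\mu]$ contained a member of $\F$, it would contain a minimal core $K'$.
Since $K'$ has minimum degree at least $\delta\ge2$, it would lie in $H-X$, and hence in $K-x$.
This contradicts the minimality of $K$.

(3) Let $d\ge5$.
Let $R$ consist of $p_0$ and its neighbors, and let $C$ consist of $p_d$ and its neighbors.
The edges at $p_0$ are row edges, those at $p_d$ are column edges, and the links form a path of length $r=d-2\ge3$.
For a sparse marking, each component of $H[T,\mu]$ is a tree in which any two vertices of degree at least three have distance $0$ or $1$ modulo $r$.
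As $d\equiv2\pmod r$, this split is a witness.

Let $d\le4$, and consider any split of $H=I_d$.
We find $I_d$ in some $H[T,\mu]$ with $\mu$ sparse.
By Lemma~\ref{lem:cross}, we may assume that there is a crossing path, and that no crossing path has length dividing $d$.
We distinguish three cases.
\begin{itemize}
\item Some crossing path has both $p_0$ and $p_d$ as inner vertices.
Then all edges are links, and a single entry gives $I_d$.
\item Some crossing path, of length $r$, has exactly one of them as an inner vertex, say $p_0$.
Then $2\le r\le d+1$ and $r\nmid d$, so $d\in\{r-1,r+1\}$.
Take a large tree $T$ with large inner degrees.
In $T^r$, a copy of $p_0$ is adjacent to a node of $T$, so there are nodes of $T$ at distances $r-1$ and $r+1$ from it.
It also has a third neighbor outside $T^r$.
This gives $I_d$.
\item No crossing path has $p_0$ or $p_d$ as an inner vertex.
Then a crossing path lies in $p_0\cdots p_d$, and its length $r$ satisfies $(d,r)\in\{(3,2),(4,3)\}$.
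By symmetry it is $p_0\cdots p_{d-1}$.
The star formed by the three edges at $p_d$ has no crossing path.
By Lemma~\ref{lem:cross}, it embeds into $H[T_0,\mu_0]$ with $p_{d-1}$ at a marked node.
Join that node to a new node that has two further new neighbors.
The copies of the crossing path on these three entries complete the star to $I_d$.\qedhere
\end{itemize}
\end{proof}

\end{document}
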